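\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\XX}{\mathbb X}
\newcommand{\kk}{\mathbf k}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}

\title{Limits of Tropical Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional tropical fans that are limits of positive combinations of tropicalizations. We prove that if the Bergman fan of a projective plane of large order $q$ is such a limit over a field, then the field has positive characteristic at most $q^6$. The proof constructs an inseparable self-correspondence of a surface from approximate knowledge of its intersection numbers. We also give an elementary obstruction in each positive characteristic. It follows that there is a matroid of rank three whose Bergman fan is a limit over no field. This answers a question of Huh in the negative, in the smallest possible rank and in all characteristics at once.
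\end{abstract}

\maketitle

\section{Introduction}

Jensen and Yu deduced from their study of stable intersections that tropicalizations of varieties span the space of tropical cycle fans \cite{JY}. The convex cone generated by tropicalizations is much harder to describe. Babaee and Huh found a two-dimensional fan with positive weights that violates the Hodge index theorem, an obstruction that persists under limits \cite{BH}. Yu showed that the Bergman fan of a non-algebraic matroid lies outside the cone \cite{Yu}. Her argument does not extend to the closure, because algebraic dependence is not preserved by approximation.

Bergman fans satisfy the Hodge index theorem and all the Hodge--Riemann relations \cite{AHK}. Huh asked whether every Bergman fan is a limit of positive multiples of classes of irreducible subvarieties of the permutohedral variety; see \cite[\S4.3]{HuhThesis} and the first problem in \cite{Yu}. We call a matroid \emph{numerically realizable} if its Bergman fan is a limit of positive combinations of tropicalizations (Definition~\ref{def:real}). Loopless matroids of rank at most two have this property, so the first case of the question concerns surfaces. It is also natural to ask whether the answer depends on the field. The analogous question for volume polynomials is raised in \cite{GHMSW,HuhVol}.

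Our main results are the following.
\begin{itemize}
\item If a projective plane of sufficiently large order $q$, Desarguesian or not, is numerically realizable over $\kk$, then $0<\chr\kk\le q^6$ (Theorem~\ref{thm:plane}). The plane over $\FF_q$ is realizable in its own characteristic. Hence the closed cones of tropical surfaces distinguish each positive characteristic from all but finitely many others.
\item For every prime $p$ there is an explicit matroid of rank three that is not numerically realizable in characteristic $p$ (Theorem~\ref{thm:p}).
\item There is a matroid of rank three that is numerically realizable over no field (Theorem~\ref{thm:all}). In particular, there is no field over which the Hodge index theorem characterizes the limits of tropicalized irreducible surfaces.
\end{itemize}
We do not prove that the order of the plane is a power of $\chr\kk$. The lower bound on $q$ is effective but very large, and the Fano plane is not covered.

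The difficulty is that the degrees and genera of the approximating surfaces are unbounded. The bound on the characteristic has to be independent of them. The model for our proof is the Frobenius map of $\mathbb P^2$ over $\FF_q$, which pulls back each rational line to $q$ times itself. We show that every surface $X$ with nearly the same intersection numbers has a self-correspondence that behaves in a similar way.

In Section~\ref{sec:sections} we use Bogomolov's inequality to produce sections of unexpectedly low degree. In Section~\ref{sec:heights} we intersect them and obtain a point of $X$ of very negative height over the algebraic closure of $\kk(X)$. In Section~\ref{sec:corr} we show that this point is a correspondence that nearly rescales all boundary classes, and that it is inseparable. Section~\ref{sec:p} treats the remaining characteristics.

Several ideas come from elsewhere. Passing from filtered vector spaces to bundles and their Harder--Narasimhan filtrations follows Faltings and W\"ustholz \cite{FW}. Lemma~\ref{lem:finite} is a geometric form of Zhang's inequality on successive minima \cite{Zhang}. Lemma~\ref{lem:pencil} is modeled on the Johnson bound of coding theory. The proof of Theorem~\ref{thm:p} adapts the rank arguments of Haemers \cite{Haemers} and Bukh--Cox \cite{BC}.

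\medskip
\noindent{\bf Notations and conventions.} The field $\kk$ is algebraically closed. Divisors may have rational coefficients. The minimum of two divisors and the positive part $D_+$ are taken coefficientwise. We fix $\eta=10^{-5}$ and $\theta=1-\eta$.

We work with a sequence of surfaces attached to a fixed matroid, suppress the index, and discard finitely many terms when needed. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this sequence. Their constants may depend on the matroid, but are uniform in all other choices. The phrase ``$q$ is large'' means that $q$ exceeds an absolute constant.

\section{Definitions and Basic Properties}
\label{sec:basics}

Let $I$ be a finite set and $\XX_I$ the permutohedral variety, with dense torus $(\kk^*)^I/\kk^*$. Its boundary divisors $D_A$ are indexed by the nonempty proper subsets of $I$, and two of them are disjoint unless the subsets are comparable. For $i\in I$ and $\emptyset\ne S\subseteq I$, put
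$$H_i=\sum_{A\ni i}D_A,\qquad Z_S=\sum_{A\supseteq S}D_A.$$
The $H_i$ are the divisors of the coordinates $s_i$, which generate a line bundle $H$. The class $\alpha_S=H-Z_S$ is generated by the $s_i$ with $i\in S$. The class $\beta=\sum_AD_A-H$ is also base point free. The projection $\XX_I\to\XX_S$ pulls $H$ back to $\alpha_S$, and pulls $D_{A'}$ back to $\sum_{A\cap S=A'}D_A$.

A two-dimensional tropical fan $\Sigma$ has a homology class in $\XX_I$. It records the degrees of the stable intersections $\Sigma\cdot\cT(Q)\cdot\cT(Q')$ with tropical hypersurfaces of generalized permutohedra. If $\Sigma$ is the tropicalization of a surface in the torus, this is the class of the closure of the surface; see \cite{FS,Katz,JY}.

\begin{definition}
\label{def:real}
A simple matroid of rank three on $I$ is \emph{numerically realizable} over $\kk$ if the class of its Bergman fan lies in the closed convex cone generated by the classes of tropicalizations of surfaces over $\kk$.
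\end{definition}

A limit in the sense of Huh's question is a limit in this sense. Indeed, if a surface lies in $D_A$ and $j\notin A$, then $D_{\{j\}}\cdot H$ vanishes on it, whereas this number is $1$ on the Bergman fan.

We write $P,Q$ for flats of rank two and put
$$L_i=D_{\{i\}},\quad E_P=D_P,\quad L=\sum_iL_i,\quad E=\sum_PE_P.$$
Let $X$ be a smooth irreducible projective surface with a generically finite morphism to $\XX_I$ whose image meets the torus. We use the same letters for divisors and their pullbacks to $X$. \emph{All intersection numbers and volumes on $X$ are rescaled so that $H^2=1$.} A sequence of such surfaces is a sequence of \emph{models} of the matroid if
\begin{equation}
\label{eq:table}
L_i\cdot E_P\to1\ \ (i\in P),\qquad E_P^2\to-1,\qquad L_i^2\to1-\#\{P:i\in P\},
\end{equation}
and all other products of two boundary divisors tend to $0$.

\begin{lemma}
\label{lem:models}
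A numerically realizable matroid has models. If a matroid has models, then so does each restriction of rank three.
\end{lemma}

\begin{proof}
Consider a homology class on which $H^2=1$ and on which every product involving a non-flat $D_A$ vanishes. The Bergman class is an example. Representing $H$ by $H_j$ with $j\notin P$ gives $E_P\cdot H=0$, so $E_P^2=-E_P\cdot L_i$ for $i\in P$. Taking $j\in P\setminus\{i\}$ gives $L_i\cdot H=L_i\cdot E_P$. Finally $1=H\cdot H_i=H\cdot L_i=H_i\cdot L_i$. Thus the class takes the limiting values in (\ref{eq:table}).

Fix an ample class $\omega$ on $\XX_I$. The linear functional $\sum D_A\cdot\omega$, summed over non-flats, is nonnegative on tropicalizations and vanishes on the Bergman class. So there are irreducible surfaces on which it tends to $0$ after rescaling. Their rescaled classes are bounded, since every nef class is dominated by a multiple of $H$ with difference an effective boundary divisor. For a non-flat $A$ and a nef class $\gamma$, the class $c\omega-\gamma$ is nef for some $c$, so $0\le D_A\cdot\gamma\le c\,D_A\cdot\omega\to0$. Nef classes span, so resolutions of these surfaces are models.

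If $S$ has rank three, then $\alpha_S^2\to1$, and the boundary divisors of non-flats of the restriction pull back to sums of boundary divisors of non-flats. So the first paragraph applies to $X\to\XX_S$.
\end{proof}

The Hodge index theorem has the following consequences on $X$, and on any smooth surface generically finite over $X$, again rescaled so that $H^2=1$. The formula
$$\|\mu\|^2=2(\mu\cdot H)^2-\mu^2$$
defines a Euclidean norm on numerical classes, and $|\mu\cdot\mu'|\le\|\mu\|\|\mu'\|$. Error terms for classes are measured in this norm. If $\gamma,\gamma'$ are nef and $(\gamma\cdot\gamma')^2>\gamma^2\gamma'^2$, then projection to their span gives
\begin{equation}
\label{eq:hodge}
\mu^2\le c\,(\mu\cdot\gamma)(\mu\cdot\gamma'),\qquad
c=\frac{2\,\gamma\cdot\gamma'}{(\gamma\cdot\gamma')^2-\gamma^2\gamma'^2},
\end{equation}
for every class $\mu$. For effective $D$, Zariski decomposition then gives
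\begin{equation}
\label{eq:vol}
\vol(D)\le(D\cdot H)^2,\qquad \vol(D)\le c\,(D\cdot\gamma)(D\cdot\gamma').
\end{equation}

From here to the end of Section~\ref{sec:corr}, we take models $X$ of a projective plane of large order $q$. By duality we may regard $I$ as the set of lines, and each flat $P$ as a point, identified with the set of lines through it. Put $n=q^2+q+1$. For $i\in P$ let
$$F_{P,i}=L_i+\sum_{Q\ni i,\ Q\ne P}E_Q\ \le\ H_i-Z_P.$$
For fixed $P$, these $q+1$ divisors have disjoint supports. Up to $o(1)$, we have $D_A=0$ for non-flats $A$, and
$$Z_P=E_P,\qquad F_{P,i}=\alpha_P,\qquad L_i=\sum_{Q\ni i}\alpha_Q-qH,\qquad \beta/q=(q+1)H-E.$$

A numerically negligible boundary curve can lie in almost all of the $H_i$. The next lemma, proved in the Appendix, is used to control such curves.

\begin{lemma}
\label{lem:clean}
After blowing up the models, there are effective divisors $N_P$ and $G_{P,i}$, for $i\in P$, such that:
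\begin{enumerate}
\item $\|N_P\|=o(1)$;
\item $M_P:=H+\alpha_P-N_P$ and all $M_P-G_{P,i}$ are nef;
\item $N_P+G_{P,i}\ge(H_i-Z_P)/10$;
\item for fixed $P$, each point of $X$ lies on at most $(q+1)/5$ of the $G_{P,i}$.
\end{enumerate}
\end{lemma}

\section{Sections of low degree}
\label{sec:sections}

Take models as in Lemma~\ref{lem:clean}, and an ample rational class $h_0=\beta/q+o(1)$. Choose a general pencil in a very ample multiple $ch_0$, and let $\widehat X$ be the blow-up of its base points. Let $h$ be $1/c$ times the class of a fiber of $\widehat X\to\mathbb P^1$. Then $h$ is nef, $h^2=0$, and $h$ has the same products as $h_0$ with classes from $X$. Up to $o(1)$,
$$E_P\cdot h=1,\qquad L_i\cdot h=0,\qquad \alpha_P\cdot h=q,\qquad H\cdot h=q+1.$$

Let $\Omega$ be an algebraic closure of $K=\kk(X)$, and let $\kk_1\subset\Omega$ be the algebraic closure of $\kk(\mathbb P^1)$. The geometric generic fiber $B$ is a smooth irreducible curve over $\kk_1$ with function field $\kk_1K$. We rescale degrees on $B$ so that $\deg(D|_B)=D\cdot h$.

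For sufficiently divisible $m$, put $V=H^0(X,mH)$ and consider the subspaces
$$U_i=s_i^{\theta m}H^0(X,\eta mH),\qquad U_P=H^0(X,mH-\theta mZ_P).$$
Then $U_i\subset U_P$ whenever $i\in P$.

\begin{definition}
A \emph{section of depth $e$ and degree $\sigma$} is a nonzero $z\in H^0(B,\mathcal L)\otimes V$, with $\deg\mathcal L=\sigma m$, whose restriction to the subscheme $emE_P|_B$ takes values in $U_P$ for every $P$.
\end{definition}

Counting conditions gives sections of degree about $q^2e$. The inclusions $U_i\subset U_P$ give a smaller exponent.

\begin{proposition}
\label{prop:sections}
There is an absolute constant $C$ with the following property. Given finitely many positive integers $e$, there are sections of depth $e$ and degree at most $Cq^{3/2}e$, all with the same $m$. Their line bundles can be taken to be multiples of one point of $B$, increasing with $e$.
\end{proposition}

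\begin{proof}
Take $m$ large and divisible. Put $r=\dim V$ and $\rho=\dim U_i$, so that $r/\rho\le2\eta^{-2}$. Put $b=em$ and $a=b/\lceil\sqrt q\,\rceil$. Near any point of $X$ there is a pair $i\in P$ such that no $L_j$ with $j\ne i$ and no $E_Q$ with $Q\ne P$ is present. The local formula
$$\cE=U_i\otimes\cO(aL_i)+U_P\otimes\cO+V\otimes\cO(-bE_P)$$
defines a vector bundle between $V\otimes\cO(-bE)$ and $V\otimes\cO(aL)$. It contains the kernel $\cE_0$ of $V\otimes\cO\to\bigoplus_P(V/U_P)\otimes\cO_{bE_P}$, with quotient $\bigoplus_iU_i\otimes\cO_{aL_i}(aL_i)$. Hence
$$2\ch_2(\cE)=\rho a^2\sum_iL_i^2+b^2\sum_P\dim(V/U_P)\,E_P^2\ \ge\ -4nrb^2,$$
and $c_1(\cE)\cdot H\ge\rho an/2$.

Let $\cG_1,\dots,\cG_l$ be the quotients of the Harder--Narasimhan filtration of $\cE$ for $h_0$, with slopes $y_1>\dots>y_l$. In characteristic zero they satisfy Bogomolov's inequality
$$2\ch_2(\cG_j)\le c_1(\cG_j)^2/\operatorname{rank}\cG_j.$$
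In characteristic $p$, the Harder--Narasimhan quotients of every sufficiently high Frobenius pullback are strongly semistable, and so satisfy the same inequality \cite[Theorems 2.7 and 3.2]{Langer}. Such a pullback multiplies $m,a,b$ by some $p^u$ and replaces $V,U_i,U_P$ by their spaces of $p^u$-th powers. These lie in the corresponding spaces for $p^um$, and $r,\rho$ are unchanged. We make this replacement, with one $u$ for all $e$.

Put $x_j=c_1(\cG_j)\cdot H$ and $w_j=x_j+\dots+x_l$. Every torsion-free quotient of $\cE$ is generically generated by $V\otimes\cO(-bE)$, so $w_j\ge-rb\,E\cdot H=-o(rb)$. All slopes lie between $-bE\cdot h$ and $aL\cdot h$. Apply (\ref{eq:hodge}) to $H$ and $h_0$, for which $c\ge1/q$. Summation by parts gives
$$-4qnrb^2\le\sum_jx_jy_j=w_1y_1-\sum_{j\ge2}w_j(y_{j-1}-y_j)\le w_1y_1+o(rb^2).$$
Since $w_1\ge\rho an/2$, we get $y_1\ge-10q(r/\rho)b^2/a\ge-40\eta^{-2}q^{3/2}b$.

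The bundle $\cG_1(-aL)$ is a subsheaf of $\cE_0$ of slope $y_1-o(b)$. The curve $B$ was chosen before $m$, so we may assume that its genus contributes less than $b$ to the Riemann--Roch bound. Then $\cG_1(-aL)|_B\otimes\mathcal L$ has a nonzero section whenever $\deg\mathcal L\ge41\eta^{-2}q^{3/2}b$. We can take $C=50\eta^{-2}$.
\end{proof}

\section{Heights and small points}
\label{sec:heights}

We now work on the threefold $B\times X_{\kk_1}$. A prime marks pullback from the second factor, while unprimed divisors are restricted to $B$ and pulled back from there. Let $f$ be the pullback of a class of degree one on $B$. We rescale so that $f\cdot H'^2=1$. A subvariety is \emph{horizontal} if it dominates $B$, and \emph{vertical} otherwise.

The minimum of two effective $\QQ$-Cartier divisors $D_1,D_2$ is $\QQ$-Cartier on a normal blow-up, on which the two divisors $D_j-\min(D_1,D_2)$ are disjoint. We pass to such blow-ups without comment. One of $D_1,D_2$ will always be vertical, so the generic fiber does not change. Horizontal cycles are identified with their strict transforms.

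For rational $e>0$ put
$$\Phi_P=\min(eE_P,Z'_P),\quad\Phi=\sum_P\Phi_P,\quad\cH=H'-\Phi,\quad\nu=eE\cdot h=(n+o(1))e.$$
Thus $0\le\Phi\le eE\equiv\nu f$. The $E_P$ are disjoint, and $H$ and $H-Z_P$ are base point free. So a multiple of $\cH$ is generated by sections locally over $B$, and $\cH$ is nef on vertical subvarieties. It follows that $\cH+\nu f\equiv H'+(eE-\Phi)$ is nef.

A point $x\in X(\Omega)$ determines a horizontal curve $C_x$. For a class $\mathcal D$, put $\mathcal D(x)=(\mathcal D\cdot C_x)/(f\cdot C_x)$. Then $\cH(x)\ge-\nu$. We call $x$ \emph{$e$-small} if $\cH(x)\le-0.99\nu$, and \emph{generic} if it lies on no curve defined over $\kk$.

For an effective horizontal divisor $Y$, let $T(Y)$ be the class of its fiber, and put
$$\tau(Y)=T(Y)\cdot H,\qquad\deg Y=H'^2\cdot Y,\qquad\hgt(Y)=\cH^2\cdot Y.$$
A component is \emph{constant} if it is the product of $B$ with a curve. If $Y$ has no constant components, then $T(Y)$ is nef.

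\begin{lemma}
\label{lem:heights}
Let $Y$ be an effective horizontal divisor.
\begin{enumerate}
\item We have $\hgt(Y)\ge-2\nu\tau(Y)$.
\item If no component of $Y$ lies in a $D'_A$, then $0\le H'\cdot\cH\cdot Y\le\deg Y$ and $\hgt(Y)\ge-\nu\tau(Y)$.
\item If $Y$ has no constant components and $\tau(Y)\le1$, then
$$\sum_PZ_P\cdot T(Y)\le q+2,\qquad\hgt(Y)\ge-2n\deg Y-2(q+2)e.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) says that $(\cH+\nu f)^2\cdot Y\ge0$. In (2) we have
$$0\le\Phi\cdot H'\cdot Y\le\sum_PZ'_P\cdot H'\cdot Y=o(1)\deg Y,$$
which gives the first claim. The second follows from $\hgt(Y)\ge-\Phi\cdot\cH\cdot Y\ge-eE\cdot\cH\cdot Y$.

In (3) we have $\|T(Y)\|\le\sqrt2$, and $\beta\cdot T(Y)\ge0$ gives the first claim. Near $\Phi_P$ we can write $\cH=\alpha'_P+(Z'_P-\Phi_P)$. By disjointness, $\Phi_P\cdot(Z'_P-\Phi_P)=eE_P\cdot(Z'_P-\Phi_P)$. Therefore
$$\Phi_P\cdot\cH\cdot Y\le(Z_P\cdot\alpha_P)\deg Y+e(E_P\cdot h)(Z_P\cdot T(Y)).$$
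Now sum over $P$.
\end{proof}

We also need the estimates
\begin{equation}
\label{eq:triple}
-\nu\le\cH^2\cdot H'\le0,\qquad \nu-o(e)\le\cH^2\cdot\Phi\le\nu.
\end{equation}
Since $\Phi\le\sum Z'_P$, we have $\Phi\cdot H'^2=0$. So $\cH^2\cdot H'=-\Phi\cdot H'\cdot\cH$, which gives the first estimate. For the second, note that $\cH$ agrees with $\alpha'_P$ on the support of $eE_P-\Phi_P$. Hence $0\le\cH^2\cdot(eE_P-\Phi_P)\le\alpha_P'^2\cdot eE_P=o(e)$.

\begin{lemma}
\label{lem:finite}
For each $e$ there are only finitely many generic $e$-small points.
\end{lemma}

\begin{proof}
By Siu's inequality, a difference $D_1-D_2$ of nef classes on a $d$-fold is big if $D_1^d>d\,D_1^{d-1}\cdot D_2$ \cite[Theorem 2.2.15]{Laz}. Take $D_1=\cH+\nu f$ and $D_2=\nu f/4$. Their difference is negative on the curve of each small point.

By (\ref{eq:triple}) we have $\cH^3\ge-2\nu$, so the difference is big on the threefold. Hence the small points lie on finitely many prime horizontal divisors $Y$. If $Y$ contains a generic point, then it lies in no $D'_A$. Also $\tau(Y)>0$, because the curves contracted by $H$ are defined over $\kk$. By Lemma~\ref{lem:heights}(2) the difference is big on $Y$. So it is negative on only finitely many curves of $Y$.
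\end{proof}

For a section $z$, let $\Delta(z)$ be the horizontal part of $\dv(z)/m$. If $z$ has depth $e$, then $\dv(z)/m\ge\theta\Phi$.

\begin{lemma}
\label{lem:parts}
Let $z$ have depth $e$ and degree $\sigma\le\eta\nu$. Then the constant part of $\Delta(z)$ has $\tau\le4\eta$, and every $Y$ with $0\le Y\le\Delta(z)$ satisfies
$$\hgt(Y)\le-\nu(\tau(Y)-7\eta).$$
\end{lemma}

\begin{proof}
Write $\Delta(z)=B\times R+Y_0$, where $Y_0$ has no constant components, and put $T=T(Y_0)$. Then $R\equiv H-T$. Before blowing up, the vertical part of $\dv(z)/m$ comes from a divisor of degree at most $\sigma$ on $B$. So it contains $eE_P$ for at most $2\eta n$ points $P$. For each other $P$, the leading coefficient of $z$ at some point of $B$ lies in $U_P$. Thus $\theta E_P=R_P+T_P$, where $0\le R_P\le R$ and $T_P\ge0$ is contained in a fiber of $Y_0$.

Choose three such points that form a triangle, with sides $1,2,3$. The class $\gamma=\alpha_{12}+\alpha_{13}+\alpha_{23}-\alpha_{123}$ is nef, being the pullback of $\beta$ from $\XX_{\{1,2,3\}}$. At the vertex $P$ on sides $i,j$, we have $\gamma\cdot E_P=1+o(1)$ and
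$$\gamma\cdot T_P\le\alpha_{ij}\cdot T_P+o(1)\le\alpha_{ij}\cdot T+o(1).$$
The three $R_P$ are disjoint, so their sum is at most $R$. Hence
$$3\theta\le\gamma\cdot(H-T)+\sum\alpha_{ij}\cdot T+o(1)\le2+H\cdot T+o(1).$$
This proves the first claim.

The difference $\dv(z)/m-\theta\Phi-\Delta(z)$ is effective and vertical. By (\ref{eq:triple}),
$$\hgt(\Delta(z))\le\cH^2\cdot(H'+\sigma f-\theta\Phi)\le-\nu(1-3\eta).$$
By Lemma~\ref{lem:heights}, $\hgt(\Delta(z)-Y)\ge-\nu(1-\tau(Y)+4\eta)$. Subtracting gives the second claim.
\end{proof}

A point on the boundary may be small merely because it lies in many $Z_P$. To exclude this we use the additional classes
$$\cM_P=M'_P-\Psi_P,\qquad\Psi_P=\sum_{i\in P}\min(eF_{P,i}/10,\ G'_{P,i}).$$
They are nef on vertical curves. Indeed, at most one summand of $\Psi_P$ meets such a curve, and the curve lies in at most one of the disjoint divisors obtained by subtracting that summand from $eF_{P,i}/10$ and from $G'_{P,i}$. So Lemma~\ref{lem:clean}(2) applies. Also $\cM_P(x)\ge-\nu/10$ for every $x$.

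\begin{proposition}
\label{prop:point}
Put $\kappa=\lceil q^{1/4}\rceil$. For some $e$ with $2\le e\le2\kappa^7$, there is an $e$-small point $x$ such that $\cM_P(x)\le-0.099\nu$ for two different points $P$.
\end{proposition}

\begin{proof}
Let $z_0,\dots,z_8$ be the sections given by Proposition~\ref{prop:sections} for the depths $e_j=2\kappa^j$. Let $Y_j$ be the non-constant part of $\Delta(z_j)$, and let $Y_*=\min_jY_j$. Then $\deg Y_*\le2Cq^{3/2}$. At depth $e_8\ge2q^2$, Lemma~\ref{lem:heights}(3) gives $\hgt(Y_*)\ge-\eta\nu$ for large $q$. So $\tau(Y_*)\le8\eta$ by Lemma~\ref{lem:parts}. On the other hand $\tau(Y_0)\ge1-4\eta$, and
$$Y_0\le Y_*+\sum_{j=0}^7(Y_j-Y_{j+1})_+.$$
Hence $\tau((Y_j-Y_{j+1})_+)\ge1/9$ for some $j$.

Put $e=e_j$. Regard $z_j$ and $z_{j+1}$ as sections of the same line bundle, of depth $e$ and degree $\sigma\le Cq^{3/2}\kappa e$. The ratio $\sigma/\nu$ is as small as we wish for large $q$. Let $z$ be a general member of their pencil. Remove the fixed part of the pencil from $\Delta(z)$, and then remove the constant components. The remaining divisor $Y$ has no component in common with $\dv(z_{j+1})$. It satisfies $\tau:=\tau(Y)\ge1/10$ and $\deg Y\le\sigma$.

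The divisor $\dv(z_{j+1})/m-\theta\Phi$ is effective, of class $\theta\cH+\eta H'+\sigma f$. Its intersection with $Y$ is an effective one-cycle. Let $\Xi$ be the horizontal part of this cycle, so that $f\cdot\Xi=\tau$. Since $\cH$ is nef on vertical curves, Lemmas~\ref{lem:heights} and~\ref{lem:parts} give
\begin{equation}
\label{eq:bez1}
\cH\cdot\Xi\le\theta\hgt(Y)+2\sigma\le-\nu(\tau-9\eta).
\end{equation}

By Lemma~\ref{lem:heights}(3), there are two points $P$ with $Z_P\cdot T(Y)\le2(q+2)/n$. Fix one of them and put $S=Z_P+N_P$, so that $M_P=2H-S$. For $Q\ne P$ and the line $i$ through both, Lemma~\ref{lem:clean}(3) gives $Z_Q/10\le G_{P,i}+S$. Hence
$$(\Phi-\Phi_P)/10\le\Psi_P+\min(eE,S'),$$
an inequality of vertical divisors. Since $\cH+\nu f$ is nef and $Y$ has no constant components,
$$(S'-\min(eE,S'))\cdot\cH\cdot Y\ge-\nu\,S\cdot T(Y).$$
Combining these, and using $\Phi\cdot\cH\cdot Y\ge-\hgt(Y)$ and $\Phi_P\cdot\cH\cdot Y\le2e$, we get
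$$\cM_P\cdot\cH\cdot Y\le2\sigma+\nu\,S\cdot T(Y)+(\hgt(Y)+2e)/10.$$
Also $\cM_P\cdot H'\cdot Y\le2\sigma$ and $\cM_P\cdot f\cdot Y\le2$. As in (\ref{eq:bez1}), it follows for large $q$ that
\begin{equation}
\label{eq:bez2}
10\,\cM_P\cdot\Xi\le-\nu(\tau-9\eta).
\end{equation}

The function $1+\cH(x)/\nu$ and the two functions $1+10\cM_P(x)/\nu$ are nonnegative. By (\ref{eq:bez1}) and (\ref{eq:bez2}), their sum has average at most $27\eta/\tau<0.01$ over the components of $\Xi$, weighted by their contributions to $f\cdot\Xi$. Some component gives the required point.
\end{proof}

\section{Small points as correspondences}
\label{sec:corr}

Given $x\in X(\Omega)$, let $\Gamma$ be a smooth projective surface whose function field is generated by $K$ and the coordinates of $x$. We choose it so that it maps to $\widehat X$ and so that $x$ defines a second morphism $\Gamma\to X$. Unprimed classes are pulled back by the first morphism and primed classes by the second. With $H^2=1$ on $\Gamma$, we have
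\begin{align*}
\cH(x)&=H'\cdot h-\sum_P\min(eE_P,Z'_P)\cdot h,\\
\cM_P(x)&=M'_P\cdot h-\sum_{i\in P}\min(eF_{P,i}/10,\ G'_{P,i})\cdot h.
\end{align*}
If $x$ lies in the divisor that appears as the second argument of a minimum, then that minimum means its first argument.

\begin{lemma}
\label{lem:pencil}
Fix $P$ and $e>0$. Let $\gamma$ be a nef class on $\Gamma$, and let $J_i$, for $i\in P$, be effective nef divisors with $\gamma-J_i$ nef. Let $s\ge e+\gamma\cdot H$. Suppose that
$$\gamma^2=o(es),\qquad\gamma\cdot h\le ne/50,\qquad\sum_{i\in P}\min(eF_{P,i},J_i)\cdot h\ge3ne/4.$$
Then $\gamma=(\gamma\cdot H)\alpha_P+o(s)$ and $q\,\gamma\cdot H+o(s)=\gamma\cdot h\ge3qe/4$.
\end{lemma}

\begin{proof}
Write $\alpha=\alpha_P$, $F_i=F_{P,i}$ and $C_i=\min(eF_i,J_i)$. The effective divisors $eF_i-C_i$ and $J_i-C_i$ have no common component, so their product is nonnegative. Since $C_i\cdot J_i\ge0$ and $F_i\cdot J_i\le\alpha\cdot\gamma$, we get
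$$C_i^2\ge eF_i\cdot C_i-e\,\alpha\cdot\gamma\ge-o(e)\|C_i\|-e\,\alpha\cdot\gamma.$$
Here $\alpha\cdot\gamma=O(s)$ and $0\le C_i\cdot H=O(e)$. It follows that $\|C_i\|^2=O(es)$, and then that $C_i^2\ge-e\,\alpha\cdot\gamma-o(es)$. The $C_i$ are disjoint, $C_i\cdot\alpha=o(e)$, and $C_i\cdot\gamma\le\gamma^2$. Hence the class
$$\xi=\sum_iC_i-\gamma-\tfrac12(q+1)e\,\alpha$$
satisfies
$$\xi^2\ge-o(es),\qquad\xi\cdot h\ge ne/5,\qquad\xi\cdot\alpha=-\gamma\cdot\alpha+o(e).$$
By (\ref{eq:hodge}) for $\alpha$ and $h$, we get $\gamma\cdot\alpha=o(s)$. The class $\gamma-\frac{\gamma\cdot H}{\alpha\cdot H}\alpha$ is orthogonal to $H$ and has square $o(s^2)$, so its norm is $o(s)$. Pairing with $h$ gives the stated equality. The final inequality holds because $\gamma\cdot h\ge C_i\cdot h$ for every $i$.
\end{proof}

\begin{lemma}
\label{lem:generic}
The point $x$ of Proposition~\ref{prop:point} is generic.
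\end{lemma}

\begin{proof}
Otherwise the second morphism factors through a smooth curve. Let $P$ be one of the two given points. Put $\gamma=M'_P$. Put $J_i=G'_{P,i}$ if $x\notin G_{P,i}$, and $J_i=0$ otherwise. These divisors are nef, and $\gamma^2=0$.

The inequality $\cM_P(x)\le-0.099\nu$ gives $\gamma\cdot h\le0.001\nu$. It also shows that the minima in $\cM_P(x)$ contribute at least $0.099\nu$. By Lemma~\ref{lem:clean}(4), those with $x\in G_{P,i}$ contribute at most $0.021\nu$. So Lemma~\ref{lem:pencil} applies with $e/10$ in place of $e$ and with $s=e+\gamma\cdot H$. It shows that $e/20\le\gamma\cdot H=O(e)$ and $\gamma/(\gamma\cdot H)=\alpha_P+o(1)$.

The left side is the same class for both points $P$, because both classes $\gamma$ come from one curve. This contradicts $\alpha_P^2\to0$ and $\alpha_P\cdot\alpha_Q\to1$ for $P\ne Q$.
\end{proof}

\begin{proposition}
\label{prop:scale}
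Let $x$ be generic and $e$-small, and put $t=(H'^2)^{1/2}$ on $\Gamma$. Then $0.7e\le t\le qe/40$, and
$$H'=tH+o(t),\qquad E'_P=tE_P+o(t)\quad\text{for all }P.$$
\end{proposition}

\begin{proof}
Products of primed classes are $t^2$ times the corresponding products on $X$. Smallness gives $H'\cdot h\le0.01\nu$. Put $s=e+H'\cdot H$. By (\ref{eq:hodge}) for $H$ and $h$, we have $t^2=O(es)$.

Fix $P$, and take $\gamma=\alpha'_P$ and $J_i=H'_i-Z'_P\equiv\gamma$. Then $\gamma^2=o(es)$. The $F_{P,i}$ are disjoint, so
$$\sum_{i\in P}\min(eF_{P,i},J_i)\ge\sum_{Q\ne P}\min(eE_Q,Z'_Q)-Z'_P.$$
Since $Z'_P\cdot h\le H'\cdot h$, the right side has $h$-degree at least $0.99\nu-2e$. Thus Lemma~\ref{lem:pencil} applies. With $t_P=\alpha'_P\cdot H$, it gives
$$\alpha'_P=t_P\alpha_P+o(s),\qquad 3e/4-o(s)\le t_P\le ne/(50q)+o(s).$$
For any line $i$ we have $H_i\le\sum_{P\ni i}(H_i-Z_P)$, because the sets $P\ni i$ cover $I$. So $H'\cdot H\le\sum_{P\ni i}t_P$, and therefore $s=O(e)$. Computing $\alpha'_P\cdot\alpha'_Q$ in two ways gives $t_Pt_Q=t^2+o(e^2)$ for $P\ne Q$. Hence every $t_P$ equals $t+o(e)$, and the bounds on $t$ follow.

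It remains to prove that $Z'_P\cdot H=o(t)$. Indeed, this gives $H'\cdot H=t+o(t)$, so $H'=tH+o(t)$. The norms defined by $H$ and by $H'/t$ are then equivalent, and $E'_P=H'-\alpha'_P+o(t)=tE_P+o(t)$.

For $Q\ne P$ we have $Z'_P\cdot\alpha_Q=Z'_P\cdot\alpha'_Q/t+o(t)=o(t)$. Take a line $i\notin P$. From $L_i=\sum_{Q\ni i}\alpha_Q-qH+o(1)$ we obtain
\begin{equation}
\label{eq:line}
Z'_P\cdot L_i=-q\,Z'_P\cdot H+o(t).
\end{equation}
Put $R=\min(tL_i,Z'_P)$. Since $(tL_i-R)\cdot(Z'_P-R)\ge0$,
\begin{equation}
\label{eq:common}
tL_i\cdot Z'_P\ge tR\cdot L_i+R\cdot Z'_P-R^2.
\end{equation}
Together with $0\le R\cdot H=O(t)$, this shows that $\|R\|=O(t)$.

For points $Q$ off the line $i$, the divisors $R$ and $E_Q$ are disjoint, so $R\cdot\alpha_Q=R\cdot H+o(t)$. If also $Q\ne P$, then $0\le R\cdot\alpha_Q\le Z'_P\cdot\alpha_Q=o(t)$. Hence $R\cdot H=o(t)$, and taking $Q=P$ gives $R\cdot\alpha_P=o(t)$. It follows that
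$$R^2\le o(t^2),\qquad R\cdot L_i\ge-o(t),\qquad R\cdot Z'_P\ge-R\cdot\alpha'_P=-o(t^2).$$
Now (\ref{eq:common}) gives $L_i\cdot Z'_P\ge-o(t)$, and (\ref{eq:line}) gives $Z'_P\cdot H=o(t)$.
\end{proof}

Generic points are the same as $\kk$-embeddings $K\to\Omega$, and $G=\Aut(\Omega/\kk)$ acts transitively on them. Let $\iota$ be the inclusion. For generic $x,y$ put
$$t(x,y)^2=\frac{[x(K)y(K):y(K)]}{[x(K)y(K):x(K)]},\qquad t(x,y)>0.$$
Then $t(x,y)t(y,w)=t(x,w)$, and $t(\iota,x)$ is the number $t$ above.

Take a smooth surface on which $x$ and $y$ both define morphisms to $X$, and normalize the pairing and the norm using $x^*H$. Let
$$\delta(x,y)=\max_D\big\|y^*D/t(x,y)-x^*D\big\|,$$
where $D$ runs over $H$ and all $E_P$. This number does not depend on the surface, and it is $G$-invariant. If $\delta(x,y)\le1/10$, then the norms defined by the unit vectors $x^*H$ and $y^*H/t(x,y)$ differ by a factor of at most $2$. In that case
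\begin{equation}
\label{eq:triangle}
\delta(y,x)\le2\delta(x,y),\qquad\delta(x,w)\le\delta(x,y)+2\delta(y,w).
\end{equation}

\begin{lemma}
\label{lem:converse}
There is $\delta_0\in(0,1/10]$, depending only on $q$, with the following property. If $\delta(\iota,x)\le\delta_0$ and $t=t(\iota,x)$, then $x$ is $e$-small for every rational $e\in[t/2,t]$.
\end{lemma}

\begin{proof}
Write $tE_P-E'_P=R-R^-$, where $R,R^-$ are effective with no common component. Then $0\le R\cdot H\le tE_P\cdot H=o(t)$, and $R^2\ge R\cdot(R-R^-)\ge-\delta_0t\|R\|$. So $\|R\|\le2\delta_0t$. Since $\min(eE_P,Z'_P)\ge eE_P-R$, we get
$$\cH(x)\le(q+2)t-\nu+O(\delta_0t).$$
This is at most $-0.99\nu$ when $q$ is large and $\delta_0$ is small.
\end{proof}

\begin{theorem}
\label{thm:plane}
There is an absolute constant $q_0$ with the following property. If a projective plane of order $q\ge q_0$ has models over $\kk$, in particular if it is numerically realizable over $\kk$, then $0<\chr\kk\le q^6$.
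\end{theorem}

\begin{proof}
By Lemma~\ref{lem:converse} and Proposition~\ref{prop:scale}, for a model far enough along the sequence, $\delta(x,y)\le\delta_0$ implies $\delta(x,y)\le\delta_0/3$. Write $x\sim y$ in this case. By (\ref{eq:triangle}), this is a $G$-invariant equivalence relation. Put
$$[x]=\{y:y\sim x,\ t(x,y)=1\}.$$
These sets partition the generic points, and $G$ permutes them. The set $[\iota]$ is finite by Lemmas~\ref{lem:converse} and~\ref{lem:finite} with $e=1$. So all of them have the same finite size $c$.

Proposition~\ref{prop:point}, Lemma~\ref{lem:generic} and Proposition~\ref{prop:scale} provide a point $x\sim\iota$ for which $t=t(\iota,x)$ satisfies
$$1<t\le q\kappa^7/20\le q^3.$$
For $g\in G$ we have $gx\sim g\iota$ and $t(g\iota,gx)=t$. So $g\iota\in[\iota]$ if and only if $gx\in[x]$. Thus $[\iota]$ and $[x]$ have the same stabilizer in $G$. It acts transitively on each of them, so it contains both point stabilizers $G_\iota$ and $G_x$ with index $c$. Consequently
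$$[G_\iota:G_\iota\cap G_x]=[G_x:G_\iota\cap G_x].$$
These indices are the separable degrees of $K\,x(K)$ over $K$ and over $x(K)$. Hence $t^2$ is the ratio of the two inseparable degrees. As $t>1$, the characteristic is positive, and $t^2\le q^6$ is a positive power of it.
\end{proof}

\section{A fan that is a limit over no field}
\label{sec:p}

Let $p$ be a prime. In this section put $q=p^5$ and $n=q^2+q+1$. The incidence graph of the projective plane over $\FF_q$ is regular and bipartite. So there is a bijection $P\mapsto i(P)$ from points to lines with $i(P)\in P$. Let $\mathsf N_p$ be the simple matroid of rank three on the set of lines whose rank-two flats with more than two elements are the sets $P^\circ=P\setminus\{i(P)\}$.

\begin{theorem}
\label{thm:p}
The matroid $\mathsf N_p$ has no models in characteristic $p$. In particular, it is not numerically realizable in characteristic $p$.
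\end{theorem}

\begin{proof}
Over $\kk$, the incidence matrix $W$ of the plane has entries
$$1-\Big(\sum_{l=0}^2x_ly_l\Big)^{q-1}=1-\prod_{j=0}^4\Big(\sum_{l=0}^2(x_ly_l)^{p^j}\Big)^{p-1},$$
where $x$ and $y$ are coordinates of a point and a line. So its rank $\rho$ satisfies
$$\rho\le1+\binom{p+1}2^5\le1+(3/4)^5q^2<n/4.$$

Suppose that $\mathsf N_p$ has models $X$. For each of them take $m$ large, and put
$$V=H^0(2mH),\qquad U_i=s_i^mH^0(mH),\qquad U_P=H^0(2mH-mZ_{P^\circ}).$$
Then $\dim U_i=(1/4+o(1))\dim V$, and $U_i\subset U_P$ for $i\in P^\circ$. For $i=i(P)$ we have $\min(H_i,Z_{P^\circ})=Z_P$, so
$$U_i\cap U_P\cong H^0\big(m(\alpha_{P^\circ}+Z_P)\big).$$
The set $P$ has rank three in $\mathsf N_p$, so $Z_P=o(1)$. By (\ref{eq:vol}) for $\alpha_{P^\circ}$ and $H$, this space has dimension $o(\dim V)$.

Consider the linear map
$$\bigoplus_PU_{i(P)}\longrightarrow\bigoplus_QV/U_Q$$
whose block $(Q,P)$ is $W_{Q,i(P)}$ times the natural map. It factors through $V\otimes\kk^\rho$, so its rank is at most $\rho\dim V$. For $Q\ne P$ the block vanishes, since either $W_{Q,i(P)}=0$ or $i(P)\in Q^\circ$. So the rank is $(n/4+o(1))\dim V$, a contradiction.
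\end{proof}

\begin{theorem}
\label{thm:all}
There is a simple matroid of rank three that is numerically realizable over no algebraically closed field.
\end{theorem}

\begin{proof}
Fix a projective plane of order $q_1\ge q_0$. Take the direct sum of its matroid and the matroids $\mathsf N_p$ for all primes $p\le q_1^6$, and truncate it to rank three. If the result were numerically realizable over $\kk$, then every summand would have models over $\kk$ by Lemma~\ref{lem:models}. Theorem~\ref{thm:plane} would give $\chr\kk=p$ for some prime $p\le q_1^6$, contradicting Theorem~\ref{thm:p}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:clean}}

Fix $P$ and write $\alpha=\alpha_P$ and $\omega=H+\alpha$. For each model take $m$ large, and put
$$V=H^0(10m\omega),\qquad U_i=H^0\big(10m\omega-m(H_i-Z_P)\big)\quad(i\in P).$$
We divide dimensions by $50m^2d$, where $d$ is the self-intersection of $H$ before rescaling, so that they approximate volumes. The classes $\omega$ and $\omega-\alpha/10$ are nef. Hence $\dim V=3+o(1)$, and the annihilator $U_i^\perp\subset V^*$ has dimension $1/5+o(1)$.

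The intersection of any ten of the $U_i$ lies in $H^0(10m\omega-m\sum F_{P,i})$, where the sum is over those ten indices, because the $F_{P,i}$ are disjoint. The class $\omega-\frac1{10}\sum F_{P,i}$ has $H$-degree $1+o(1)$. By (\ref{eq:vol}), the intersection has dimension at most $1+o(1)$. So for any ten indices, the sum map $\bigoplus U_i^\perp\to V^*$ has a kernel of dimension $o(1)$. Averaging over the choices of ten indices, we find that every subspace $W\subset V^*$ satisfies
$$a(W):=\frac1{q+1}\sum_{i\in P}\dim(W\cap U_i^\perp)\le\tfrac1{10}\dim W+o(1).$$

Choose $W$ to maximize $a(W)-\frac15\dim W$. The maximum is nonnegative, so $\dim W=o(1)$. Put $V_0=W^\perp$. Blow up $X$ so that the base ideals of $V_0$ and of all the $V_0\cap U_i$ become invertible. Write their divisors as $10mN_P$ and $10m(N_P+G_{P,i})$. Then (2) and (3) hold.

For (4), regard $V_0$ as a base point free system in $|10mM_P|$. Evaluation at a point is a nonzero functional on $V_0$. Extend it to $\lambda\in V^*\setminus W$. If the point lies on $G_{P,i}$, then $\lambda\in W+U_i^\perp$, so adjoining $\lambda$ to $W$ enlarges $W\cap U_i^\perp$. By the maximality of $W$, this happens for at most $(q+1)/5$ indices.

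For (1) we use Okounkov bodies. Before rescaling, the volume of a big divisor on a surface is twice the area of its Okounkov body; see \cite{LM}, and \cite{Bou} for arbitrary characteristic. Fix a flag valuation on the original model, before choosing $m$. The number of its values on $V_0\setminus\{0\}$ is the vector space dimension of $V_0$. These values are lattice points in a square whose side is linear in $m$. By Pick's formula, the area of their convex hull is at least their number minus a term linear in $m$. A translate of this convex hull lies in the Okounkov body of $10mM_P$. For large $m$ it follows that $M_P^2\ge3-o(1)$.

Now $\omega^2-M_P^2=N_P\cdot\omega+N_P\cdot M_P$ is a sum of two nonnegative numbers, so both are $o(1)$. Hence $N_P^2=N_P\cdot\omega-N_P\cdot M_P=o(1)$, and $0\le N_P\cdot H\le N_P\cdot\omega=o(1)$. This proves (1).

All four properties are preserved by further blow-ups, so a common blow-up works for every $P$. \qed

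\end{document}
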